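\documentclass{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\e}{\mathbf{e}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

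\title[$s$-Schr\"odinger maps on the line]{Global regularity for $s$-Schr\"odinger maps on the line with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $s\in(\frac12,1)$ we prove that the $s$-Schr\"odinger map equation
\[
\partial_t u=u\wedge(-\Delta)^s u,\qquad u:\R\times\R\to\S^2,
\]
is globally well-posed in $H^\sigma$, $\sigma>s+\frac12$, for data of arbitrary size. In particular, smooth solutions do not blow up. Every datum in the energy space $H^s$ has a global solution which is continuous in that space and conserves the energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix $s\in(\frac12,1)$. The subject of this paper is the Cauchy problem for the $s$-Schr\"odinger map equation on the line,
\begin{equation}\label{eq:main}
\partial_t u=u\wedge(-\Delta)^s u,\qquad u:\R\times\R\to\S^2 .
\end{equation}
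For $Q\in\S^2$ we take data in $H^\sigma_Q:=\{u:\R\to\S^2:\ u-Q\in H^\sigma(\R)\}$. The conserved energy is $\|u\|_{\dot H^s}^2$.

We prove global regularity without any smallness assumption.

\begin{theorem}\label{th:main}
Let $s\in(\frac12,1)$, $\sigma\ge s$ and $u_0\in H^\sigma_Q$. Then \eqref{eq:main} has a solution $u\in C(\R,H^\sigma_Q)$ with $u(0)=u_0$ which conserves the energy and satisfies
\begin{equation}\label{eq:growth}
\|u(t)-Q\|_{H^\sigma}\le Ce^{C|t|}\big(1+\|u_0-Q\|_{H^\sigma}\big).
\end{equation}
Here $C$ depends only on $s$, $\sigma$ and the energy.

If $\sigma>s+\frac12$, the solution is unique in $L^\infty_{\rm loc}(\R,H^\sigma_Q)$, and $u_0\mapsto u$ is continuous from $H^\sigma_Q$ to $C([-T,T],H^\sigma_Q)$ for every $T$. In particular, data in $\bigcap_\sigma H^\sigma_Q$ have global smooth solutions.
\end{theorem}

We do not claim uniqueness when $s\le\sigma\le s+\frac12$.

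The well-posedness theory of $s$-Schr\"odinger maps for $s\in(\frac12,1)$ was proposed by Dughayshim, Reyes Farina and Schikorra \cite{DRS}, who solved a model equation for small data and short times in dimension at least four. For the geometric equation, Dughayshim \cite{D} treated small data in subcritical Besov spaces. Dughayshim and Schikorra \cite{DS} obtained global solutions for small critical Besov norm in dimension at least five. For large data, global weak solutions can be constructed by compactness, see \cite{PG,WLX}. To our knowledge, Theorem \ref{th:main} is the first large-data regularity result for any $s\in(\frac12,1)$ in any dimension. For these $s$ the line is the only energy-subcritical domain.

On the line both endpoint equations are completely integrable. For $s=1$ global regularity is classical \cite{SSB,CSU}. For $s=\frac12$ the global theory of G\'erard and Lenzmann \cite{GL1,GL2} rests on a Lax pair; see also \cite{TT}. We know of no such structure in between.

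Subcriticality alone does not give regularity. After rescaling, the part of $u$ at frequency $N$ is a wave $z$ of unit frequency and size $\eps=N^{\frac12-s}$. It has to be followed for the time $N^{2s}=\eps^{-4s/(2s-1)}$, and this exponent is unbounded as $s\downarrow\frac12$. The closest work on such time scales is that of Ifrim and Tataru on cubic Schr\"odinger equations, based on frequency-localized conservation laws and on interaction Morawetz estimates in the spirit of \cite{PV}. They reach all times in the defocusing case \cite{IT1}. Without a sign condition they reach the time $\eps^{-8}$ \cite{IT2}, which here would correspond to $s\ge\frac23$. The sphere is a focusing target, and one has to allow for solitary waves, which violate the global space-time estimates.

The main new ingredient, Theorem \ref{th:model}, reaches the time $\eps^{-B}$ for every $B$. The idea is the following. A small soliton occupies a frequency interval whose length is comparable to its mass. Hence it cannot sit at a frequency $p$ around which all averages of $|\hat z|^2$ are small. Now consider
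\[
W(p)=\int(\eta-p)_+|\hat z(\eta)|^2\,d\eta .
\]
By conservation of mass and momentum, a wave with spectrum on one side of $p$ does not change $W(p)$ by interacting with itself. So at a good frequency $p$ only waves of different velocities contribute to $\partial_tW(p)$. The good frequencies depend on time. We select them by touching $W$ from above with parabolas, a device familiar from elliptic regularity theory \cite{CC}. The envelope of these parabolas yields approximate transport equations, and these in turn control the interactions between different velocities.

The remaining tools are known: the div-curl lemma \cite{Ta}, in the quantitative form used for Schr\"odinger maps in \cite{WZ}; parallel frames \cite{CSU}, which we build on the low frequencies as in \cite{Tao}; frequency envelopes \cite{Tao}; and the canonical coordinate on $\S^2$ of Holstein and Primakoff \cite{HP}.

{\bf Outline.} Section \ref{s:prelim} fixes notation and contains the div-curl lemma. Section \ref{s:model} proves the long-time estimate for a scalar equation at unit frequency. Section \ref{s:bilinear} sets up a bootstrap for \eqref{eq:main} and derives bilinear estimates from it. Section \ref{s:multi} uses them to reduce each dyadic piece of $u$ to the scalar equation. The bootstrap is closed, and Theorem \ref{th:main} is proved, in Section \ref{s:global}. Elementary lemmas and the short-time theory are in the appendices.

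\section{Notation, conventions and preliminaries}\label{s:prelim}
We write $\alpha=2s\in(1,2)$, $\omega(\xi)=|\xi|^\alpha$, $D=-i\partial_x$ and $L=(-\Delta)^s=\omega(D)$. The Fourier transform acts in $x$ and is unitary, and the \emph{spectrum} of $f$ is the support of $\hat f$. The convolution kernel of $a(D)$ is $\check a$. The norm $\|\cdot\|_p$ is taken in $x$ at a fixed time, while $L^p_{t,x}$ refers to $\R\times[0,T]$. Translations are $f^h(x)=f(x+h)$. Frequency scales are powers of two.

We have $Lf(x)=c_s\int(f(x)-f(y))|x-y|^{-1-\alpha}dy$, as a principal value. Since $H^s$ is an algebra, \eqref{eq:main} makes sense in $H^{-s}$ for $u\in H^s_Q$. Symmetrizing gives
\[
\int\psi\cdot u\wedge Lu=-\frac{c_s}2\iint\frac{(\psi(x)-\psi(y))\cdot u(x)\wedge u(y)}{|x-y|^{1+\alpha}}\,dx\,dy,
\]
so solutions satisfy
\begin{equation}\label{eq:ut}
\|\partial_tu\|_{\dot H^{-s}}\aleq\|u\|_{\dot H^s}.
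\end{equation}
Every solution in $L^\infty_tH^s_Q$ conserves $\|u-Q\|_2$, because $v=u-Q$ obeys $\langle\partial_tv,v\rangle=\langle Lv,v\wedge Q\rangle=0$. Solutions in $L^\infty_tH^2_Q$ have $\partial_tu\in C_tL^2$ and also conserve the energy.

\subsection*{Frequency projections}
Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and support in $[-\frac32,\frac32]$. Set
\[
P_{\xi,r}=\chi\big((D-\xi)/r\big),\qquad P_{\le N}=P_{0,N},\qquad P_N=P_{\le N}-P_{\le N/2},\qquad P_{>N}=1-P_{\le N},
\]
and $u_N=P_Nu$, $u_{\le N}=P_{\le N}u$, $u_{>N}=P_{>N}u$. A multiplier is \emph{adapted} to an interval of radius $r$ if it is supported there and its $j$-th derivative is $O(r^{-j})$ for each $j$.

\subsection*{Averages}
Fix an even $\phi\approx\jap{x}^{-\alpha}$ with $\int\phi=1$, $|\phi'|\aleq\phi$ and spectrum in $[-1,1]$. One obtains it by convolving $\jap x^{-\alpha}$ with a nonnegative band-limited Schwartz function. Put $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)$. For $\ell\le\ell'$,
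\begin{equation}\label{eq:phi}
\phi_\ell*\phi_{\ell'}\aleq\phi_{\ell'},\qquad \frac{\ell}{\ell'}\,\phi_\ell\aleq\phi_{\ell'}\aleq\frac{\ell'}{\ell}\,\phi_\ell .
\end{equation}
If $P$ is adapted to an interval of radius $r$, then $|Pf|^2\aleq\phi_{1/r}*|f|^2$.

We write $f\preceq g$ if $|f|\le\int|g^h|\,d\varpi(h)$ for a measure $\varpi\ge0$ of mass $O(1)$ which does not depend on $(x,t)$. If the right-hand side is a sum, each summand may have its own measure. The quantity
\[
\cB(f,g):=\sup_{h\in\R}\big\||f|\,|g^h|\big\|_{L^2_{t,x}}
\]
is a seminorm in each argument, and $f\preceq f'$ implies $\cB(f,g)\aleq\cB(f',g)$.

\subsection*{Potentials}
Let $\rho\ge0$ be a function on $\R\times[0,T]$ and $V$ a compact interval. A \emph{potential} for $\rho$ with \emph{velocities} in $V$ and \emph{error} $R=R(t)$ is a bounded Lipschitz function $\Phi$ such that almost everywhere
\[
\partial_x\Phi\ge\rho,\qquad \min_{v\in V}|\partial_t\Phi-v\,\partial_x\Phi|\le R(t).
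\]
Its \emph{cost} is $\|\Phi\|_{L^\infty_{t,x}}+\int_0^TR$. Potentials with the same $V$ may be added and averaged over translations.

The next lemma is a version of the div-curl lemma in \cite{WZ}.

\begin{lemma}\label{la:divcurl}
Let $\Phi_i$ be a potential for $\rho_i$ with velocities in $V_i$ and error $R_i$, and let $|\Phi_i|\le S_i$, for $i=1,2$. Then
\[
\dist(V_1,V_2)\,\sup_h\iint\rho_1\rho_2^h\,dx\,dt\aleq S_1S_2+S_1\int R_2+S_2\int R_1 .
\]
\end{lemma}
\begin{proof}
We may assume that $h=0$, that $V_1$ lies to the right of $V_2$, and, after mollifying, that the $\Phi_i$ are smooth in $x$. Then
\[
\frac d{dt}\int\chi(x/\ell)\,\Phi_1\partial_x\Phi_2=\int\chi(x/\ell)\big(\partial_t\Phi_1\partial_x\Phi_2-\partial_x\Phi_1\partial_t\Phi_2\big)-\frac1\ell\int\chi'(x/\ell)\,\Phi_1\partial_t\Phi_2 .
\]
The bracket is at least $\dist(V_1,V_2)\partial_x\Phi_1\partial_x\Phi_2-R_1\partial_x\Phi_2-R_2\partial_x\Phi_1$. Since $\int\partial_x\Phi_i\le2S_i$, the last term is $O(S_1R_2)+O(1/\ell)$. Integrate in $t$ and let $\ell\to\infty$.
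\end{proof}

\section{Long-time estimates at unit frequency}\label{s:model}
Fix integers $B\ge2$, $K\ge4$ and dyadic numbers $d\le10^{-4}/B$, $d'\le d/128$. Let $\cP(z,z')$ be a real polynomial on $\C^2=\R^4$ whose terms have degrees between $4$ and $K$, and which satisfies
\[
\cP(z,z')=\cP(z',z)=\cP(e^{i\gamma}z,e^{i\gamma}z'),\qquad\gamma\in\R .
\]
Let $k$ be the kernel of $LP_{\le16}$. It is real and even, and $|k|+|k'|\aleq\jap{x}^{-1-\alpha}$. Define
\[
\cN(w)(x)=\int k(x-y)\,(\partial_{\bar z}\cP)(w(x),w(y))\,dy .
\]
This section is devoted to the following result.

\begin{theorem}\label{th:model}
There is $C_*=C_*(B,K)$ with the following property. Let $\theta>0$ be small in terms of $B,K$, let $\eps>0$ be small in terms of all the preceding data, and let $\Lambda$ be the power of $4$ in $[\eps^{-\theta},4\eps^{-\theta})$. Let $T\le\eps^{-B}$ and $\eps^B\le m\le\eps$.

Suppose that $z\in C^1([0,T],L^2)$ has spectrum in $[-32K,32K]$, with $\|z\|_2^2\le m$ and $\|\partial_tz\|_2\le1$. Suppose that $A$ is real and bounded, has spectrum in $[-d'/64,d'/64]$, and $\|\partial_xA\|_2\le1$. For $\frac18\le|\xi|\le8$ define $F_\xi$ by
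\begin{equation}\label{eq:model}
\partial_tz=iLz+i\cN(P_{\xi,d}z)-iAz+F_\xi,
\end{equation}
and suppose that for all these $\xi$ and all $h\in\R$
\begin{equation}\label{eq:force}
\big\|P_{\xi,d'}F_\xi\cdot(P_{\xi,d'}z)^h\big\|_{L^1_{t,x}}+\big\|\partial_xA\,|(P_{\xi,d'}z)^h|^2\big\|_{L^1_{t,x}}\le\eps m .
\end{equation}
Then:
\begin{enumerate}
\item For $\xi\in\Lambda^{-1}\Z$ with $\frac15\le|\xi|\le5$, the function $|P_{\xi,1/\Lambda}z|^2$ has a potential with velocities within $\Lambda^{-1/4}$ of $\omega'(\xi)$ and cost at most $\Lambda^{C_*}m$.
\item For all $t\in[0,T]$ we have $\int_{1/4\le|\eta|\le4}|\hat z(\eta,t)|^2d\eta\le\|z(0)\|_2^2+m/\Lambda$.
\end{enumerate}
\end{theorem}

In this section $X\lap Y$ means $X\le\Lambda^CY$ with $C=C(B,K)$. This absorbs constants, even those depending on $\theta$, and powers of $\log(1/\eps)$. We take $\theta$ so small that all the factors $\Lambda^C$ below are at most $\eps^{-1/2}$.

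\subsection{Regular frequencies}
We say that $\xi$ is \emph{$(\lambda,\delta)$-regular} at time $t$ if
\[
\int_{|\eta-\xi|\le r}|\hat z(\eta,t)|^2\,d\eta\le\lambda r\qquad\text{for all real }r\ge\delta .
\]
Let $r_0\approx\eps^B$ be dyadic, let $c_0=(10K)^{-2}$, and let $C_0\ge100/c_0$ be a dyadic constant. For $0\le j\le j_*:=2B+2$ set $\lambda_j=\Lambda^{4j+4}m$, and let $\cA_j$ be the closed $10jd$-neighbourhood of $\{\frac15\le|\xi|\le5\}$. All $\cA_j$ lie in $\{\frac18\le|\xi|\le8\}$. Put $\Theta=\sum\phi_\ell$, summed over dyadic $1\le\ell\le\eps^{-10B}$, so that $\int\Theta\lap1$.

For dyadic $r\in[r_0,d]$ and $\eta\in\frac r\Lambda\Z$ define
\[
\rho^j_{\eta,r}=\begin{cases}\Theta*|P_{\eta,r/\Lambda}z|^2&\text{if $\eta\in\cA_j$ and $\eta$ is $(\lambda_j,r/\Lambda)$-regular at time $t$,}\\0&\text{otherwise.}\end{cases}
\]
Interactions between regular frequencies at distance about $r$ are measured by
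\[
y^j_{\eta,r}(t)=\sum_{\eta':\ c_0r\le|\eta'-\eta|\le5r}\int\rho^j_{\eta,r}\,\rho^j_{\eta',r}\,dx,\qquad Y_j=\sum_r r\sum_\eta\int_0^Ty^j_{\eta,r}\,dt .
\]
We are going to prove $Y_j\lap m(m+Y_{j+1})$.

\subsection{Flux estimates}
For real functions $a$ and $\varphi$ set
\[
G_{a,\varphi}(w)=\Re\int\varphi\,\bar w\,a(D)w\,dy,\qquad G'_{a,\varphi}(w)[f]=\Re\int\varphi\,\big(\bar f\,a(D)w+\bar w\,a(D)f\big)\,dy,
\]
and $\cQ_{a,\varphi}(w)=G'_{a,\varphi}(w)[i\cN(w)]$. As spatial weights we use $1$ and
\[
\varphi_{\ell,x}(y)=\int_{y-x}^\infty\phi_\ell,\qquad\ell\ge1 .
\]
The spectrum of $\varphi_{\ell,x}$ lies in $[-1/\ell,1/\ell]$, and $\partial_x\varphi_{\ell,x}=\phi_\ell(\cdot-x)$. We begin with the local conservation of mass and momentum.

\begin{lemma}\label{la:cons}
Let $a(\eta)=\eta-p$ with $|p|\le9$, and let $w\in L^2$ have bounded spectrum and $\|w\|_\infty\aleq1$. Then $\cQ_{a,1}(w)=0$ and $|\cQ_{a,\varphi_{\ell,x}}(w)|\aleq(\phi_\ell*|w|^4)(x)$.
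\end{lemma}
\begin{proof}
The symmetries of $\cP$ show that $\mathcal R(z,z')=2\Re(i\bar z\,\partial_{\bar z}\cP(z,z'))$ is antisymmetric. So the multiplier $1$ contributes
\[
\frac12\iint(\varphi(y)-\varphi(y'))\,k(y-y')\,\mathcal R(w(y),w(y'))\,dy\,dy' .
\]
The multiplier $\eta$ contributes $-2\Re\int\varphi\,\overline{\cN(w)}\,\partial_yw-\Re\int\varphi'\,\bar w\,\cN(w)$. Here $2\Re(\overline{\cN(w)}\partial_yw)=\int k(y-y')\,\partial_y[\cP(w(y),w(y'))]\,dy'$. Since $k'$ is odd, an integration by parts turns the first term into
\[
\iint\Big(\varphi'(y)k(y-y')+\frac12(\varphi(y)-\varphi(y'))k'(y-y')\Big)\cP(w(y),w(y'))\,dy\,dy' .
\]
Everything vanishes for $\varphi=1$. For $\varphi=\varphi_{\ell,x}$ use $\int|\varphi(y+h)-\varphi(y)|\jap h^{-1-\alpha}dh\aleq(\phi*\phi_\ell)(y-x)$ and \eqref{eq:phi}.
\end{proof}

Let $j<j_*$, $\xi\in\cA_j$, and let $\delta\in[r_0/\Lambda,\Lambda^{-1/2}]$ be dyadic. We call $a$ \emph{admissible} for $(\xi,\delta)$ at time $t$ if
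\begin{equation}\label{eq:weight}
a(\eta)=\frac1\delta\int(\eta-p)_+\,d\varsigma(p),\qquad\int d\varsigma=\int p\,d\varsigma=0,\qquad\int|d\varsigma|\le4,
\end{equation}
where the real measure $\varsigma$ is carried by finitely many $(16\Lambda^2\lambda_j,r_0/\Lambda)$-regular points of $[\xi-2\delta,\xi+2\delta]$. Such an $a$ is supported in this interval, and $|\check a(h)|\aleq\delta\jap{\delta h}^{-2}\aleq\phi_{1/\delta}(h)$.

\begin{lemma}[Flux estimate]\label{la:flux}
There are functions $E_{\xi,\delta}(t)\ge0$ with
\begin{equation}\label{eq:Esum}
\delta'\sum_{\xi\in\delta'\Z\cap\cA_j}\int_0^TE_{\xi,\delta}\,dt\lap Y_{j+1}+\eps m\qquad\text{for all dyadic }\delta'\le\delta,
\end{equation}
such that at each time, for all admissible $a$, all $x\in\R$ and all $\ell\ge\Lambda/\delta$,
\begin{align}
|G'_{a,1}(z)[\partial_tz]|&\le E_{\xi,\delta},\label{eq:flux1}\\
\big|G'_{a,\varphi_{\ell,x}}(z)[\partial_tz]-\omega'(\xi)\,\partial_xG_{a,\varphi_{\ell,x}}(z)\big|&\le C\delta\,\big(\phi_\ell*|P_{\xi,C_0\delta}z|^2\big)(x)+E_{\xi,\delta}.\label{eq:flux2}
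\end{align}
\end{lemma}
\begin{proof}
Let $\varphi\in\{1,\varphi_{\ell,x}\}$. We call a term \emph{acceptable} if it is bounded by functions of $t$ which do not depend on $a,x,\ell$ and which obey \eqref{eq:Esum}. Note that $G'_{a,\varphi}(z)[f]$ only involves the frequencies of $z$ and $f$ within $3\delta$ of $\xi$. We insert the four terms of \eqref{eq:model}. The contribution of $F_\xi$ is acceptable by \eqref{eq:force} and the bound on $\check a$.

\underline{The linear term.} Replace $z$ by $w=P_{\xi,C_0\delta}z$. On the spectrum of $w$, write $\omega$ as its tangent line at $\xi$ plus $\delta^2\tilde\omega$, where $\tilde\omega$ is real and adapted to an interval of radius $\approx\delta$. The tangent line contributes exactly $\omega'(\xi)\partial_xG_{a,\varphi}(z)$. The rest is
\[
\delta^2\Re\, i\int\bar w\,[\varphi,\tilde\omega(D)]\,a(D)w .
\]
This is zero for $\varphi=1$. Otherwise it is $O(\delta\,\phi_\ell*|w|^2)$, because $|\varphi(y+h)-\varphi(y)|\aleq|h|\jap{\delta h}^2\phi_\ell(y-x)$.

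\underline{The term $-iAz$.} It contributes $\Im\int\varphi\,\bar z\,[a(D),A]z$. Split $A=P_{\le\delta}A+\sum_{\delta<r\le d'/64}P_rA$. In the piece at scale $r\ge\delta$ both copies of $z$ may be replaced by $P_{\xi,5r}z$. For $r>\delta$ we use $|P_rA|\aleq r^{-1}\phi_{1/r}*|\partial_xA|$. For $A_0=P_{\le\delta}A$ we use
\[
\int|\check a(h)|\,|A_0^h-A_0|\,dh\aleq\delta^{-1}\,\Theta*|\partial_xA_0|+\delta^{-1}\eps^{5B}.
\]
To see this, note that $\Theta(h)\gtrsim\jap h^{-1}$ for $|h|\le\eps^{-10B}$, and that $|A_0^h-A_0|\aleq|h|^{1/2}$ for larger $h$. So the contribution is
\[
\lap\sum_{\delta\le r\le d'/64}\frac1r\int(\Theta*|\partial_xA|)\,|P_{\xi,5r}z|^2\,dy+\eps^{3B}m .
\]
Cover $\cA_j$ by $O(1)$ intervals $|\xi-\xi_0|\le d'/2$, on each of which $z$ may be replaced by $P_{\xi_0,d'}z$. Lemma \ref{la:bessel} and \eqref{eq:force} show that this term is acceptable.

\underline{The nonlinear term.} It equals $\cQ_{a,\varphi}(P_{\xi,d}z)$. We may assume that $\cP$ is homogeneous of degree $l$. Then $\cQ_{a,\varphi}$ is the diagonal of a symmetric real $l$-linear form. This form is a finite sum of integrals of $\varphi$ against a product of translates of its $l$ arguments, exactly half of them conjugated. The translations are averaged with the kernels $k$ and $\check a$.

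We will telescope around a centre $p$. A difference $\cQ(P_{p,r}w)-\cQ(P_{p,r/2}w)$ is a sum of $\lap1$ terms $\cQ(w_1,\dots,w_l)$. Here $w_i$ arises from $w$ through a multiplier adapted to the interval of radius $r/\Lambda$ around a point $\eta_i\in\frac r\Lambda\Z$, and
\[
|\eta_i-p|\le2r,\qquad|\eta_1-p|\ge r/3 .
\]
One of the integrals making up such a term is called \emph{transversal} if
\[
\operatorname{diam}\{\eta_i\}>\frac r{10K}\quad\text{and}\quad\Big|\sum\pm\eta_i\Big|\le c_0r,
\]
with the minus signs at the conjugated factors. By Lemma \ref{la:pairs}, the $\eta_i$ then contain two disjoint pairs, each at distance at least $c_0r$.

Below, $p$ is always within $r$ of the support of $\varsigma$. Hence all $\eta_i$ belong to $\cA_{j+1}$ and are $(\lambda_{j+1},r/\Lambda)$-regular. We apply the Cauchy--Schwarz inequality to the two pairs and bound the other factors in $L^\infty$. By \eqref{eq:phi}, a transversal integral is
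\begin{equation}\label{eq:transv}
\lap\sum_{|\eta-p|\le2r}y^{j+1}_{\eta,r}.
\end{equation}

Let $r_*=\max\{C_0\delta,r_0\}$. For the scales $r_*<r\le d$ we telescope $z$ around $p=\xi$. An integral vanishes unless some $\eta_i$ lies within $3\delta+r/\Lambda$ of $\xi$ and $|\sum\pm\eta_i|\le\delta+Kr/\Lambda$. So all nonzero integrals are transversal.

It remains to treat $\cQ_{a,\varphi}(w)$ for $w=P_{\xi,r_*}z$. If $r_*=r_0$, it is $O(\|w\|_4^4)=O(m^2r_0)$, which is acceptable. Otherwise write
\[
\cQ_{a,\varphi}=\frac1\delta\int\cQ_{a_p,\varphi}\,d\varsigma(p),\qquad a_p=(\cdot-p)_+,
\]
and telescope $w=P_{p,4r_*}w$ around $p$ down to the scale $r_0$. At scale $r$ we may multiply $a_p$ by $\chi((\cdot-p)/(4Kr))$, after which its kernel is $O(r\phi_{1/r})$. The last term $\delta^{-1}\cQ_{a_p,\varphi}(P_{p,r_0}w)$ is again $O(m^2r_0)$. Transversal integrals obey \eqref{eq:transv} with an extra factor $r/\delta$. Two cases are left.

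Suppose that $\operatorname{diam}\{\eta_i\}\le r/(10K)$. Then every sum $\sum\pm w_i$, and its image under $\cN$, has spectrum within $r/4$ of $\eta_1$. There $a_p$ equals either $0$ or $\eta-p$. By polarization and Lemma \ref{la:cons}, $\cQ_{a_p,\varphi}(w_1,\dots,w_l)$ is zero for $\varphi=1$ and is $O(\sum_i\phi_\ell*|w_i|^4)$ for $\varphi=\varphi_{\ell,x}$.

Suppose instead that $|\sum\pm\eta_i|>c_0r$. Then $\varphi$ may be replaced in that integral by $(1-P_{0,c_0r/4})\varphi$. This function is zero for $\varphi=1$, and is $O(r^{-1}(\phi_{1/r}*\phi_\ell)(\cdot-x))$ for $\varphi=\varphi_{\ell,x}$. So the integral is $O(\sum_i\phi_\ell*\phi_{1/r}*|w_i|^4)$.

Since $p$ is regular, Bernstein's inequality gives $\|w_i\|_\infty^2\lap mr^2$. Moreover $|w_i|^2\aleq\phi_{\Lambda/r}*|w|^2$, and $\phi_\ell*\phi_{\Lambda/r}\aleq(\delta/r)\phi_\ell$ by \eqref{eq:phi}. So the last two cases contribute
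\[
\lap\frac1\delta\sum_{r\le4C_0\delta}mr^2\,\frac\delta r\,\phi_\ell*|w|^2\lap m\delta\,\phi_\ell*|w|^2,
\]
which is less than the first term on the right of \eqref{eq:flux2}.

Finally, all transversal integrals together are
\[
\lap\sum_r\min\{1,r/\delta\}\sum_{|\eta-\xi|\le2r+2\delta}y^{j+1}_{\eta,r}.
\]
In the sum over $\xi\in\delta'\Z$ each pair $(\eta,r)$ occurs $O((r+\delta)/\delta')$ times, and $\min\{1,r/\delta\}(r+\delta)\le2r$. So this term is acceptable.
\end{proof}

\subsection{The envelope}
Let $\lambda\ge\lambda_0$ and $\vartheta\in\{0,1/\Lambda\}$. At a fixed $(x,t)$, with $\varphi=\varphi_{\ell,x}$, set
\[
W(p)=G_{(\cdot-p)_+,\,1+\vartheta\varphi}(z)=\int(\eta-p)_+f(\eta)\,d\eta,\qquad f=|\hat z|^2+\vartheta\Re\big(\overline{\widehat{\varphi z}}\,\hat z\big).
\]
Thus $W\in C^1$ and $W''=f$. Define
\[
\overline W(\xi)=\max_\varpi\int\big(W(p)-\lambda(p-\xi)^2\big)\,d\varpi(p),
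\]
where $\varpi$ runs over the finitely supported probability measures with mean $\xi$. In other words, $\overline W(\xi)-\lambda\xi^2$ is the concave envelope of $W(p)-\lambda p^2$. The latter function tends to $-\infty$ superlinearly. So a supporting line of the envelope at $\xi$ touches its graph at points $p_1\le\xi\le p_2$, possibly equal, and these carry a maximizer $\varpi_\xi$. We call $[p_1,p_2]$ the \emph{contact interval} of $\xi$. On its interior $\overline W''=2\lambda$.

\begin{lemma}\label{la:env}
\begin{enumerate}
\item The points $p_1,p_2$ are $(16\lambda,r_0/\Lambda)$-regular.
\item We have $p_2-p_1\le m/\lambda$ and $0\le\overline W(\xi)-W(\xi)\le2m^2/\lambda$.
\item Let $\xi$ be $(C\lambda/\Lambda,\delta)$-regular for a constant $C$ and some $\delta\ge r_0/\Lambda$. Then $p_2-p_1\le\delta/100$ and $\overline W(\xi)-W(\xi)\aleq\lambda\delta^2/\Lambda$.
\end{enumerate}
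\end{lemma}
\begin{proof}
Suppose that $p$ is $(\lambda',r)$-regular for some $r\ge r_0/\Lambda$. We claim that
\begin{equation}\label{eq:log}
\int_{|\eta-p|\le r}\big|f-|\hat z|^2\big|\,d\eta\aleq\Lambda^{-1}\log(1/\eps)\,\lambda'r .
\end{equation}
The part of $z$ with spectrum within $2r$ of $p$ contributes at most $(2\lambda'r)^{1/2}$ to $\|\varphi z\|_2$. For the rest we use $|\hat\varphi(\eta)|\aleq1/|\eta|$. Each of the $O(\log(1/\eps))$ dyadic shells around $p$ then contributes $O(\sqrt{\lambda'})$ to $|\widehat{\varphi z}|$ on $[p-r,p+r]$. This gives \eqref{eq:log}.

For (1), let $p\in\{p_1,p_2\}$, and let $\lambda'$ be the least number for which $p$ is $(\lambda',r_0/\Lambda)$-regular. Since a parabola touches $W$ from above at $p$,
\[
\int(2r-|\eta-p|)_+f\,d\eta=W(p+2r)-2W(p)+W(p-2r)\le8\lambda r^2 .
\]
With \eqref{eq:log} this yields $\lambda'\le8\lambda+\lambda'/2$.

For (2) and (3), the slopes of $W(p)-\lambda p^2$ at $p_1$ and $p_2$ agree. Hence
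\[
2\lambda(p_2-p_1)=\int_{p_1}^{p_2}f,\qquad 0\le\overline W(\xi)-W(\xi)\le(p_2-p_1)\int_{p_1}^{p_2}|f| .
\]
We always have $\int|f|\le2m$. In case (3), \eqref{eq:log} gives $\int_{p_1}^{p_2}|f|\aleq\frac\lambda\Lambda(p_2-p_1+\delta)$.
\end{proof}

Our substitute for the mass of $z$ near the frequency $\xi$ is
\[
\cM^{\lambda,\vartheta}_{\xi,\delta}(x,t)=\frac1\delta\big(\overline W(\xi-\delta)-2\overline W(\xi)+\overline W(\xi+\delta)\big).
\]
With $W$ in place of $\overline W$ this would be the integral of $f$ against the tent $(1-|\eta-\xi|/\delta)_+$. So in the situation of Lemma \ref{la:env}(3),
\begin{equation}\label{eq:Msize}
|\cM^{\lambda,\vartheta}_{\xi,\delta}|\aleq\lambda\delta/\Lambda .
\end{equation}

By Lemma \ref{la:env}(2), the maximum defining $\overline W(\xi)$ may be restricted to measures on $[\xi-1,\xi+1]$. It is then a maximum of $C^1$ functions of $(x,t)$ with uniformly bounded gradients. Hence it is Lipschitz, and wherever it is differentiable its gradient is that of any maximizer. Therefore almost everywhere
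\begin{equation}\label{eq:Mder}
\partial_t\cM^{\lambda,\vartheta}_{\xi,\delta}=G'_{a,1}(z)[\partial_tz]+\vartheta\,G'_{a,\varphi_{\ell,x}}(z)[\partial_tz],\qquad\partial_x\cM^{\lambda,\vartheta}_{\xi,\delta}=\vartheta\,G_{a,\phi_\ell(\cdot-x)}(z),
\end{equation}
where $a$ is given by \eqref{eq:weight} with $\varsigma=\varpi_{\xi-\delta}-2\varpi_\xi+\varpi_{\xi+\delta}$. The weight $a$ depends on $(x,t)$, but it is not differentiated. By Lemma \ref{la:env}(1) it is admissible whenever $\lambda\le\Lambda^2\lambda_j$ and the three contact intervals have length at most $\delta$.

\begin{lemma}\label{la:potential}
Let $j<j_*$, let $\delta\in[r_0/\Lambda,1/\Lambda]$ be dyadic, and let $\xi\in\delta\Z\cap\cA_j$. Consider the function which equals $|P_{\xi,\delta}z|^2$ at the times when $\xi$ is $(\lambda_j,\delta)$-regular, and $0$ at other times. It has a potential $\Phi_\xi$ with velocities within $\Lambda^{3/4}\delta$ of $\omega'(\xi)$ and error $R_\xi$, where
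\[
|\Phi_\xi|\lap m\delta,\qquad\delta\sum_\xi\int_0^TR_\xi\,dt\lap Y_{j+1}+\eps m .
\]
\end{lemma}
\begin{proof}
\underline{A cutoff in time.} Let $\lambda=\Lambda\lambda_j$ and
\[
\Xi(t)=\max_{\delta\le r\le\Lambda^{-1/2}}\frac{\cM^{\lambda,0}_{\xi,r}(t)}{\lambda r}.
\]
If $\xi$ is $(\lambda_j,\delta)$-regular, then $\chi(20\Xi)=1$ by \eqref{eq:Msize}.

Conversely, suppose that $\Xi<\frac18$, as is the case on the support of $\chi(20\Xi)$. We claim that for each dyadic $r\in[\delta,\Lambda^{-1/2}]$ the contact intervals of $\xi$ and $\xi\pm r$ are shorter than $r/2$. For $r=\Lambda^{-1/2}$ this follows from Lemma \ref{la:env}(2). For smaller $r$, note that for $\vartheta=0$ the function $\overline W$ is convex, being a supremum of averages of translates of $W$ minus constants. Thus $\cM^{\lambda,0}_{\xi,2r}$ is the integral of a tent against the positive measure $\overline W''$. A contact interval of length $r/2$ or more would force $\cM^{\lambda,0}_{\xi,2r}\ge2\lambda\cdot\frac14\cdot\frac r2$, that is, $\Xi\ge\frac18$. This proves the claim.

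It has two consequences. By Lemma \ref{la:env}(1), $\xi$ is $(32\Lambda\lambda_j,\delta)$-regular on the support of $\chi(20\Xi)$. By \eqref{eq:Mder} and \eqref{eq:flux1},
\begin{equation}\label{eq:cutoff}
|\partial_t\chi(20\Xi)|\aleq\frac1{m\delta}\sum_{\delta\le r\le\Lambda^{-1/2}}E_{\xi,r}.
\end{equation}

\underline{The potential.} Put $\tau=\Lambda^{-1/4}$ and fix $J=J(B,\theta)$ with $\tau^J\le\eps^{3B}$. Set
\[
\ell=\Lambda/\delta,\qquad\delta_i=C_0^i\delta,\qquad\rho_i=\phi_\ell*|P_{\xi,\delta_i}z|^2,\qquad\Psi_i=\Lambda\,\cM^{\Lambda^2\lambda_j,\,1/\Lambda}_{\xi,\delta_i}.
\]
Let $1\le i\le J$, so that $\delta_i\le\Lambda^{-1/2}$, and let $t$ be in the support of the cutoff. Lemma \ref{la:env}(3) applies to $\xi$ and $\xi\pm\delta_i$ for every $x$. Thus $|\Psi_i|\lap m\delta$, and the weight $a$ in \eqref{eq:Mder} is admissible for $(\xi,\delta_i)$. Jensen's inequality for the two outer measures gives
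\[
a(\eta)\ge\Big(1-\frac{|\eta-\xi|}{\delta_i}\Big)_+-\frac1{50}\mathbf 1_{|\eta-\xi|\le\delta_i/100}\ge\frac12\chi\Big(\frac{\eta-\xi}{\delta_{i-1}}\Big)^2 .
\]
We apply Lemma \ref{la:garding} to $P_{\xi,\delta_{i+1}}z$, and then Lemma \ref{la:flux}. This gives
\[
\partial_x\Psi_i\ge\frac12\rho_{i-1}-\frac C\Lambda\rho_{i+1},\qquad|(\partial_t-\omega'(\xi)\partial_x)\Psi_i|\le C\delta\rho_{i+1}+2\Lambda E_{\xi,\delta_i}.
\]
To absorb the terms $\rho_{i+1}$ we sum over $i$. Let
\[
\Psi=\sum_{i=1}^J\tau^{i-1}\Psi_i+C'\tau^JG_{1,\varphi_{\ell,x}}(z).
\]
For a large constant $C'$, the $x$-derivative of the last term is at least $\tau^J(\rho_J+\rho_{J+1})$. Both of its derivatives are $O(\tau^J)$. Since $\tau^{i-1}=\Lambda^{1/2}\tau^{i+1}$, we find
\[
\partial_x\Psi\ge\frac14\sum_{i=0}^{J+1}\tau^i\rho_i,\qquad|(\partial_t-\omega'(\xi)\partial_x)\Psi|\le\Lambda^{3/4}\delta\,\partial_x\Psi+2\Lambda\sum_{i=1}^JE_{\xi,\delta_i}+C\eps^{3B}.
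\]
By \eqref{eq:phi}, $|P_{\xi,\delta}z|^2\aleq\Lambda\rho_0$. So $\Phi_\xi=\Lambda^2\chi(20\Xi)\Psi$ has the required properties, in view of \eqref{eq:cutoff} and \eqref{eq:Esum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:model}]
Consider a pair $\eta,\eta'$ which contributes to $y^j_{\eta,r}$, and let $\delta=r/\Lambda$. Then $|\omega'(\eta)-\omega'(\eta')|\approx r\gg\Lambda^{3/4}\delta$. Lemmas \ref{la:potential} and \ref{la:divcurl} give
\[
r\iint\rho^j_{\eta,r}\rho^j_{\eta',r}\lap(m\delta)^2+m\delta\int(R_\eta+R_{\eta'}).
\]
There are $O(1/\delta)$ points $\eta$, each with $O(\Lambda)$ partners, and $O(\log(1/\eps))$ scales $r$. Hence $Y_j\lap m(m+Y_{j+1})$, and so
\[
Y_j\le\Lambda^Cm^2+\eps^{1/2}Y_{j+1},\qquad j<j_* .
\]
Trivially $Y_{j_*}\lap Tm^2\le\eps^{-B}m^2$. Iterating, we get $Y_1\lap m^2\le\eps m$.

Every frequency is $(\lambda_0,1/\Lambda)$-regular at all times. So (1) is Lemma \ref{la:potential} with $j=0$ and $\delta=1/\Lambda$.

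For (2), sum $\cM^{\lambda_0,0}_{\xi,1/\Lambda}$ over $\xi\in\Lambda^{-1}\Z\cap\cA_0$. By Lemma \ref{la:env}(2), the sum is within $O(m/\Lambda^2)$ of the integral of $|\hat z|^2$ against a sum of tents. That sum of tents is at most $1$, and equals $1$ for $\frac14\le|\eta|\le4$. By \eqref{eq:Mder} and Lemma \ref{la:flux}, the total variation in time is $\lap\eps m$.
\end{proof}

\section{Bilinear estimates in moving frames}\label{s:bilinear}
We return to \eqref{eq:main}. Fix $\sigma\ge1$. We choose constants in the following order. Take an integer $B\ge2\sigma/(s-\frac12)$ and dyadic numbers $K\ge100B\sigma$ and $d\le10^{-4}/B$. Set
\[
\kappa=\frac1{100B},\qquad d_1=\frac d{K^8},\qquad d'=\frac{d_1}{128},\qquad\mu_0=16^{-K-2}(8K)^{-K}.
\]
Next choose dyadic numbers $d_2$, $\mu_1$, $\mu$, each sufficiently small in terms of all earlier constants. Then choose a large $C_1$, and finally a small $\eps_0$. Implicit constants may depend on all of these except $\eps_0$.

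A \emph{frequency envelope} is a sequence $(c_N)_{N\ge1}$ such that
\begin{equation}\label{eq:envelope}
\eps_0N^{-\sigma}\le c_N\le\eps_0N^{-s},\qquad N^{1/2}c_N\text{ is nonincreasing},\qquad N^\sigma c_N\text{ is nondecreasing}.
\end{equation}
We put $c_N=\eps_0$ for $N<1$, and
\[
\eps_N=\eps_0N^{\frac12-s},\qquad\fb_{M,N}=\eps_N^{1-\kappa}c_NM^{-s}.
\]
For $N\ge1$ the choice of $B$ gives $N^{-2}\ge\eps_N^B$ and $c_N^2\ge\eps_N^B$. The choice of $K$ then gives
\begin{equation}\label{eq:negl}
N\eps_N^K\aleq\fb_{M,H}\qquad\text{if }M\aleq N\aleq H\le\eps_N^{-20B}N .
\end{equation}

In this section and the next, $u\in L^\infty([0,T],H^2_Q)$ is a solution with $T\le1$ and $\|u\|_{\dot H^s}\le\eps_0/2$.

\subsection{The frames}
For $M\ge\mu$, Bernstein's inequality gives $\|u_{>M}\|_\infty+M^{-1}\|\partial_xu_{\le M}\|_\infty\aleq\eps_M$. So we can define
\[
n_M=\frac{u_{\le M}}{|u_{\le M}|},\qquad\gamma_M=\frac{|\partial_xn_M|}M\quad(M>\mu),\qquad\gamma_\mu=\frac{|\partial_xn_\mu|}\mu+\Big(\int\frac{|n_\mu^h-n_\mu|^2}{|h|^{1+\alpha}}\,dh\Big)^{\frac12}.
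\]
Then $\gamma_M\aleq\eps_M$. For $M\le1$, \eqref{eq:ut} gives $\|\partial_tu_{\le M}\|_{H^1}\aleq\eps_0$. Integrating in time, we obtain
\begin{equation}\label{eq:stationary}
\big\|\sup_t\gamma_M\big\|_{L^2_x}\aleq\eps_0,\qquad\mu\le M\le1 .
\end{equation}

Let $N\ge1$ and $n=n_{\mu N}$. Choose a positively oriented orthonormal frame $(e_1,e_2,n)$ by parallel transport, first in $t$ along $x=0$ and then in $x$. With $\e=\e^N=e_1+ie_2$ and the bilinear dot product,
\begin{equation}\label{eq:frame}
\partial_x\e=-b_1n,\qquad\partial_t\e=-b_0n-iA\e,\qquad\partial_xA=\Im(b_1\bar b_0),\qquad A(0,t)=0 .
\end{equation}
Here $b_1=\e\cdot\partial_xn$, $b_0=\e\cdot\partial_tn$, and $A$ is real. Set
\[
\zeta=\zeta^N=\e\cdot u=\e\cdot u_{>\mu N},\qquad\nu=n\cdot u=\sqrt{1-|\zeta|^2},\qquad\text{so that}\quad u=\Re(\bar\zeta\e)+\nu n .
\]
Let $\nu_K(\zeta)$ and $Z(\zeta)$ be the Taylor polynomials of order $K$ of $\nu$ and of $\zeta\sqrt{2/(1+\nu)}$. The unknown at frequency $N$ is
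\[
z=z^N=Z(P_{\le16N}\zeta^N).
\]

\begin{lemma}\label{la:slow}
Each of $\e$, $n$ and $|u_{\le\mu N}|^{\pm1}$ is the sum of a bounded function with spectrum in $[-C_K\mu N,C_K\mu N]$ and an error which is $O(\eps_N^K)$ in $L^2\cap L^\infty$. Here $C_K$ depends only on $K$. The same holds, with $N=1$ in the spectrum, after the rescaling $x\mapsto x/N$.
\end{lemma}
\begin{proof}
Rescale, and write $U=u_{\le\mu}$ and $\eps=\eps_N$. Since $|U|^2-1=O(\eps)$ in $L^2\cap L^\infty$, Taylor expansion to order $2K$ gives the claim for powers of $|U|$ and for $n$.

Next, $\partial_x\e=-|U|^{-2}(\e\cdot\partial_xU)U=:\Omega\e$. The matrix $\Omega$ is $O(\eps)$ in $L^2\cap L^\infty$. Up to $O(\eps^{2K})$ it has spectrum in $[-M_0,M_0]$, where $M_0/\mu$ depends only on $K$. With $M_i=4^iM_0$ we get $\|P_{>M_0}\e\|_2\aleq\eps$ and
\[
\|P_{>M_{i+1}}\e\|_2\aleq\eps\|P_{>M_i}\e\|_2+\eps^{2K}.
\]
So $\|P_{>M_{2K}}\e\|_2\aleq\eps^{2K}$. Interpolation with $\|\partial_x\e\|_2\aleq1$ gives the $L^\infty$ bound.
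\end{proof}

Split each $P_H$, in a scale-invariant way, into $O(1/d_2)$ pieces $P_I$. Each $P_I$ is adapted to an interval $I$ of radius $d_2H$ whose centre $\xi_I$ satisfies $H/2\le|\xi_I|\le3H/2$. We write $H_I=H$, and $I^*$ for the concentric interval of twice the length.

\begin{lemma}\label{la:pointwise}
For $N\ge1$ we have
\begin{gather}
n_M-n_{M/2}\preceq\gamma_M\quad(M>\mu),\qquad P_{\le M}\zeta^N\preceq\sum_{\mu N\le M'\le M}\gamma_{M'}\quad(M\ge\mu N),\label{eq:pw1}\\
N\gamma_N\preceq\gamma_1+\sum_{2\le M\le N}M|P_Mz^M|+\sum_{\mu\le M\le16N}\eps_MM\gamma_M,\label{eq:pw2}\\
u_N-R_N\preceq\sum_{N/2\le H_I\le2N}|P_Iz^N|+\eps_N|u_{>N/(8K)}|,\qquad\text{where }\|R_N\|_2\aleq\eps_N^K.\label{eq:pw3}
\end{gather}
The implicit constants here do not depend on $C_1$.
\end{lemma}
\begin{proof}
Since $u_{\le M/2}=P_{\le M/2}(|u_{\le M}|n_M)$, the vector $n_M\wedge u_{\le M/2}$ is an average at scale $1/M$ of bounded multiples of $n_M\wedge n_M^h$. This proves the first part of \eqref{eq:pw1}. For the second, $P_{\le M}\zeta^N=[P_{\le M},\e]\cdot u+\e\cdot u_{\le M}$. The commutator is $\preceq\gamma_{\mu N}$, and the last term is $O(|n_M-n_{\mu N}|)$.

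For \eqref{eq:pw2} put $\Gamma_M=|n_M\wedge\partial_xu_{\le M}|\approx M\gamma_M$. For $M\ge2$,
\[
\Gamma_M\le\Gamma_{M/2}+CM\eps_M\big(|n_M-n_{M/2}|+|n_M-n_{\mu M}|\big)+|\e^M\cdot\partial_xu_M| .
\]
Since $\zeta^M=\e^M\cdot u_{>\mu M}$, we have $\e^M\cdot\partial_xu_M-\partial_xP_M\zeta^M\preceq M\eps_M\gamma_{\mu M}$. Also $P_M\zeta^M-P_Mz^M\preceq\eps_M|P_{\le16M}\zeta^M|$. Apply \eqref{eq:pw1} and sum over $M$.

For \eqref{eq:pw3} insert $\zeta=z+P_{>16N}\zeta-(z-P_{\le16N}\zeta)$ into $u=\Re(\bar\zeta\e)+\nu n$. Replace $\nu$ by $\nu_K(\zeta)$, and replace $\e,n$ by their band-limited parts, also inside the terms that are nonlinear in $\zeta=\e\cdot u_{>\mu N}$. The errors form $R_N$. Then $P_N$ annihilates the contributions of $n$ and of $P_{>16N}\zeta$, and $z$ gives the first sum. The remaining terms have between $2$ and $K$ factors $u_{>\mu N}$. To reach frequency $N$, one of these factors must be $u_{>N/(8K)}$.
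\end{proof}

\subsection{The bootstrap hypothesis}
From now on we assume that on $[0,T]$, for all $N\ge1$:
\begin{itemize}
\item[(H1)] $\|u_N(t)\|_2\le2C_1c_N$;
\item[(H2)] if $N/2\le H_I\le2N$, then $|P_Iz^N|^2$ has a potential with velocities in $\omega'(I^*)$ and cost at most $\eps_N^{-\kappa}c_N^2$.
\end{itemize}
By Lemma \ref{la:divcurl}, two such pieces satisfy
\begin{equation}\label{eq:zz}
\cB(P_Jz^M,P_Iz^N)\aleq\fb_{M,N}\qquad\text{if }M\le N\text{ and }\dist(I^*,J^*)\gtrsim N .
\end{equation}
The next two lemmas transfer this estimate to $u$ and $\zeta$. They are trivial when the largest frequency involved is $O(1)$, since their left-hand sides are then $O(\eps_0^2)$.

\begin{lemma}[Low-high estimate]\label{la:lowhigh}
If $\mu\le M\le\mu_0N$, then $\cB(\gamma_M,u_N)\aleq\fb_{M,N}$.
\end{lemma}
\begin{proof}
\underline{First we show}, for $N\ge1$ and $N/2\le H_I\le2N$, that
\begin{equation}\label{eq:gammaz}
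\cB(\gamma_M,P_Iz^N)\aleq\fb_{M,N}\qquad\text{if }\mu\le M\le16^{-K-2}N .
\end{equation}
For $M\le1$, \eqref{eq:stationary} provides a time-independent potential for $\gamma_M^2$, so Lemma \ref{la:divcurl} applies. In general, let $X_M=\max_{\mu\le M'\le M}M'\cB(\gamma_{M'},P_Iz^N)$. For $1\le M\le N/16$, we obtain from \eqref{eq:pw2}, \eqref{eq:zz} and $s<1$ that
\[
X_M\aleq M\fb_{M,N}+\eps_0X_M+\eps_MX_{16M}.
\]
Absorb the middle term, and iterate until the frequency exceeds $N/16$. The first terms form a geometric series, and each of the last $K$ steps gains a factor $O(\eps_N)$. Thus $X_M\aleq M\fb_{M,N}+\eps_N^KX_N$. Since $X_N\aleq N$, \eqref{eq:negl} gives \eqref{eq:gammaz}.

\underline{Now we pass to $u_N$.} Let $S_N=\sum_{H\ge N}\cB(\gamma_M,u_H)$, which is $O(1)$ for $N\gtrsim1$. By \eqref{eq:pw3}, \eqref{eq:gammaz} and \eqref{eq:negl},
\[
S_N\aleq\fb_{M,N}+\eps_NS_{N/(8K)}\qquad\text{if }N\ge\max\{1,16^{K+2}M\}.
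\]
Iterate this $K$ times and use \eqref{eq:negl} again.
\end{proof}

We collect the low frequencies seen from the frame $\e^N$ in the bounded function
\begin{equation}\label{eq:g}
g=g^N=\gamma_{\mu N}+|P_{\le\mu_1N}\zeta^N|+\Big(\int N\jap{Nh}^{-1-\alpha}|n_{\mu N}^h-n_{\mu N}|^2\,dh\Big)^{\frac12}.
\end{equation}

\begin{lemma}\label{la:bilinear}
Let $N,N'\ge1$ and $N_0=\min\{N,N'\}$. Suppose that $H=H_I$ satisfies $\mu_1N<H\le\eps_{N_0}^{-20B}N_0$.
\begin{enumerate}
\item If $\mu N'\le M\le\mu_0H/8$, then $\cB(P_I\zeta^N,P_{\le M}\zeta^{N'})\aleq\fb_{N_0,H}$.
\item If $N'=N$ and $H\ge d_1N/2$, then $\cB(P_I\zeta^N,g^N)\aleq\log(2N)\,\fb_{N,H}$.
\item If $\mu_1N'<H_J\le H$ and $|\xi_I-\xi_J|\ge d_1H$, then $\cB(P_I\zeta^N,P_J\zeta^{N'})\aleq\fb_{N_0,H}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde u_H=u_{\le4H}-u_{\le H/8}$. Lemma \ref{la:slow} gives $P_I\zeta^N=P_I(\e^N\cdot\tilde u_H)+O(\eps_N^K)$ in $L^2$. By Lemma \ref{la:lowhigh}, we may therefore use the bound $\fb_{M,H}$ whenever $P_I\zeta^N$ is paired with $\gamma_M$, $M\le\mu_0H/4$. The price is a single error $O(\eps_N^K)$, which is harmless by \eqref{eq:negl}. Together with \eqref{eq:pw1} this proves (1).

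\underline{Proof of (2).} Only the last term of \eqref{eq:g} remains. Write $n_{\mu N}=n_\mu+f$. The part $n_\mu$ contributes at most $N^{-s}\gamma_\mu$. We claim that
\[
\cB(f^h-f,\tilde u_H)\aleq\min\{\jap{Nh},N\}^s\,\fb_{N,H}.
\]
For $|h|\ge1$ this follows from \eqref{eq:pw1}. For $|h|<1$ pick $M\in[\mu,\mu N]$ with $M\approx N/\jap{Nh}$. Then $f^h-f\preceq\sum_{M\le M'\le\mu N}\gamma_{M'}+|h|\gamma_\mu$, which gives the claim. Now square and integrate in $h$.

\underline{Change of frame.} For $H\ge1$ we claim that
\begin{equation}\label{eq:change}
\big\||P_I\zeta^N|-|P_I\zeta^H|\big\|_{L^2_{t,x}}\aleq\fb_{N_0,H}.
\end{equation}
Indeed, $\e^h-\e\preceq N|h|\gamma_{\mu N}$ for $\e=\e^N$. So $P_I(\e^N\cdot\tilde u_H)-\e^N\cdot P_Iu$ has $L^2_{t,x}$ norm $\aleq\cB(\gamma_{\mu N},\tilde u_H)$, and likewise for $\e^H$. At each point, $\e^N$ is within $O(|n_{\mu N}-n_{\mu H}|)$ of a unimodular multiple of $\e^H$. Now \eqref{eq:change} follows from \eqref{eq:pw1} and Lemma \ref{la:lowhigh}.

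\underline{Proof of (3).} We show by induction on $0\le i\le K$, for all $N,N',I,J$ in the stated frequency ranges, that
\[
\cB(P_I\zeta^N,P_J\zeta^{N'})\aleq\fb_{N_0,H}+\eps_H^i\qquad\text{if }|\xi_I-\xi_J|\ge(100K)^i\sqrt{d_2}\,H .
\]
The case $i=0$ is trivial, and $i=K$ gives (3). Assume the statement for $i$, and consider $i+1$. By (1) we may suppose that $H_J>\mu_0H/16$. By \eqref{eq:change} we may suppose that $N=H_I$ and $N'=H_J$.

Then \eqref{eq:zz} bounds $\cB(P_Iz^N,P_Jz^{N'})$. It remains to estimate
\[
P_Iz^N\,(P_Jz^{N'})^h-P_I\zeta^N\,(P_J\zeta^{N'})^h .
\]
In the nonlinear part of $z^N$, split $P_{\le16N}\zeta^N$ into the pieces $P_{I'}\zeta^N$ with $\mu_1N<H_{I'}\le16N$ and the piece $P_{\le\mu_1N}\zeta^N$, to which we assign the centre $0$. Do the same for $z^{N'}$. We obtain $O(1)$ terms. Each consists of two groups of at most $K$ pieces, with at least four pieces in total.

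In each group there is one more unconjugated than conjugated piece. The signed sums of the centres are $\xi_I$ and $\xi_J$, up to $O(K(d_2+\mu_1)H)$. Hence some piece of the first group and some piece of the second have centres at distance at least $|\xi_I-\xi_J|/(4K)$. The larger of their frequencies lies between $\sqrt{d_2}H/4$ and $16H$. If one of the two pieces has centre $0$, we apply (1). Otherwise we apply the induction hypothesis. The remaining pieces are $O(\eps_H)$ in $L^\infty$, and the induction step follows.
\end{proof}

\section{Multilinear estimates}\label{s:multi}
Fix $N\ge1$ and replace $u$ by $u(x/N,t/N^\alpha)$, so that the frequency $N$ becomes $1$. Write $\eps=\eps_N$ and $\beta=N^{1/2}c_N\le\eps$. Now $\|u\|_{\dot H^s}\le\eps$, and the time interval has length at most $\eps^{-B}$.

Consider the parametrization of the sphere
\[
\mathbf u(z)=\big(z\sqrt{1-|z|^2/4},\ 1-|z|^2/2\big)\in\C\times\R .
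\]
Its inverse is $(\zeta,\nu)\mapsto\zeta\sqrt{2/(1+\nu)}$. Let $\cP$ consist of the terms of degrees $4$ to $K$ in the Taylor series of $2\,\mathbf u(z)\cdot\mathbf u(z')$. The goal of this section is the following.

\begin{proposition}\label{pr:reduction}
Under {\rm(H1)} and {\rm(H2)}, the functions $z$ and $P_{\le d'/128}A$ satisfy the hypotheses of Theorem \ref{th:model} with some $m\approx\beta^2$.
\end{proposition}

We first record the Hamiltonian form of the equation in a constant frame.

\begin{lemma}\label{la:hamilton}
Let $\frac18\le|\xi|\le8$. If $w$ has spectrum within $d/(2K)$ of $\xi$ and $\|w\|_2\aleq\eps$, then in $L^2$
\[
Z'(w)\big[i\nu_K(w)Lw-iwL\nu_K(w)\big]=iLZ(w)+i\cN(Z(w))+O(\eps^K).
\]
Here $Z'$ is the real differential of $Z$.
\end{lemma}
\begin{proof}
Write $\mathbf u(z)=(\zeta,\nu)$ with $\zeta=\varrho z$. Then $a:=\partial_z\zeta=\varrho-|z|^2/(8\varrho)$ and $c:=\partial_{\bar z}\zeta=-z^2/(8\varrho)$. Hence $a^2-|c|^2=\nu$ and $az-c\bar z=\zeta$. For $Y=(Y',Y_3)\in\C\times\R$ put
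\[
\dot z=2i\,\partial_{\bar z}\mathbf u(z)\cdot Y=i(aY'+c\overline{Y'}-zY_3).
\]
The corresponding variation of $\zeta$ is $a\dot z+c\bar{\dot z}=i(\nu Y'-\zeta Y_3)$.

Take $Y=L\mathbf u(z)$. We see that $z\mapsto\zeta$ carries the vector field $2i\,\partial_{\bar z}\mathbf u(z)\cdot L\mathbf u(z)$ to $i(\nu L\zeta-\zeta L\nu)$. The linear part of the former is $iLz$. In all terms of degree less than $K$ in $w$, the operator $L$ acts on functions with spectrum in $[-16,16]$, so it equals convolution with $k$. Hence these terms agree on the two sides of the claim. The finitely many other terms are $O(\eps^K)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:reduction}]
By (H1), $\|z\|_2\aleq\|u_{>\mu}\|_2\aleq\beta$, so we take $m=C\beta^2$ with $C\ge1$. By \eqref{eq:ut}, $b_0$ and $b_1$ are $O(\eps)$ in $L^2\cap L^\infty$. Thus \eqref{eq:frame} gives $\|A\|_\infty+\|\partial_xA\|_2+\|\partial_tz\|_2\aleq\eps$. It remains to prove \eqref{eq:force}. Terms which are $O(\eps^{2B+2})$ in $L^\infty_tL^2_x$ contribute $O(\eps^2m)$ to it, and we call them \emph{negligible}.

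\underline{Step 1: very high frequencies.} Let $H_*\approx\eps^{-3B}$ be dyadic and $L'=LP_{\le H_*}$. We claim that
\begin{equation}\label{eq:trunc}
\|u\wedge(L-L')u\|_{H^{-2}}\aleq1/H_* .
\end{equation}
Let $H>H_*$, and test $u\wedge Lu_H$ with $\psi$, where $\|\psi\|_{H^2}\le1$. The part $\psi_{>H/8}$ gives $O(H^{s-2})$. For $\psi_0=\psi_{\le H/8}$ we may replace the first $u$ by $\tilde u_H$. With $k_H$ the kernel of $LP_H$, we get
\[
\frac12\iint k_H(x-y)\,(\psi_0(x)-\psi_0(y))\cdot\tilde u_H(x)\wedge\tilde u_H(y)\,dx\,dy=O\big(H^{\alpha-1}\|\tilde u_H\|_2^2\big)=O(1/H).
\]
This proves \eqref{eq:trunc}. Next, $\|\zeta\|_{H^s}\aleq1$, so in $L^2$
\begin{equation}\label{eq:atoms}
\zeta=P_{\le\mu_1}\zeta+\zeta'+O(H_*^{-3}),\qquad\zeta'=\sum_{\mu_1<H_I\le H_*^6}\zeta_I,\qquad\zeta_I=P_I\zeta .
\end{equation}
The error stays negligible after applying $L'$. The same is true of $\nu-\nu_K(\zeta)$ and of the errors in Lemma \ref{la:slow}. We call the $\zeta_I$ \emph{atoms}; there are $O(\log(1/\eps))$ of them.

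\underline{Step 2: monomials.} A bounded function is \emph{slow} if, up to $O(\eps^K)$ in $L^2\cap L^\infty$, it has spectrum in $[-C\mu_1,C\mu_1]$, where $C$ depends only on $K$. Products of boundedly many translates of slow functions are slow. By Lemma \ref{la:slow}, the functions $\e$, $n$, $|U|^{\pm1}$, $b_0$ and $b_1$ are slow, where $U=u_{\le\mu}$.

A \emph{coefficient of order} $j\in\{0,1,2\}$ is a slow function $c$ with $c\preceq g^j$. For example, $b_1$ and $P_{\le\mu_1}\zeta$ have order $1$. At the cost of a negligible error we may apply $P_{\le C\mu_1}$ to a coefficient, and this preserves its order.

A \emph{monomial of order} $j$ is the product of such a coefficient with $l\ge0$ translated, possibly conjugated, atoms. Its \emph{height} is $H=\max\{1,\max H_I\}$. We say that it \emph{has charge} $q\in\Z$ in each of the following cases:
\begin{itemize}
\item $j=0$, and the number of unconjugated atoms minus the number of conjugated ones is $q$;
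\item $j=1$ and $l+1\equiv q \pmod 2$;
\item $j=2$.
\end{itemize}
Under multiplication charges add, and so do orders, capped at $2$. Conjugation reverses the charge.

An \emph{expansion} of charge $q$ is a negligible term plus a superposition of monomials of charge $q$, with total weight $O(1)$ for each choice of atoms. In a \emph{weighted expansion} this weight may be $O(H^\alpha)$. The \emph{leading part} consists of the monomials of order $0$.

By \eqref{eq:atoms}, $\zeta$ and $z$ have expansions of charge $1$, and $\nu$ has one of charge $0$. Their leading parts are $\zeta'$, $Z(P_{\le16}\zeta')$ and $\nu_K(\zeta')$.

\underline{Step 3: expansion of the equation.} For a real vector field $X$ write $X^e=\e\cdot X$ and $X^n=n\cdot X$. Then
\[
(X\wedge Y)^e=i(X^nY^e-Y^nX^e),\qquad(X\wedge Y)^n=\Im(\overline{X^e}Y^e).
\]
Let $\Delta_h(x)=|\int_x^{x+h}|b_1||$. By \eqref{eq:frame},
\[
|\e\cdot n^h|+|n\cdot\e^h|\aleq\Delta_h,\qquad|\e\cdot\e^h|+|\e\cdot\bar\e^h-2|+|n\cdot n^h-1|\aleq\Delta_h^2 .
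\]
After division by $\jap h^2$, these five functions are coefficients of order $1$ and $2$ respectively.

Let $S$ be convolution with a real kernel $\check S$. Insert $X=\Re(\overline{X^e}\e)+X^nn$ into $SX$. We find the following rule. If $X^e$ has charge $1$ and $X^n$ has charge $0$, then
\begin{equation}\label{eq:rule}
(SX)^e-SX^e\text{ has charge }1,\qquad(SX)^n-SX^n\text{ has charge }0,
\end{equation}
neither has a leading part, and the weights are multiplied by $O(\int\jap h^2|\check S|)$.

We apply this to $S=LP_M$, $\mu<M\le H_*$, and to each monomial in $u=\Re(\bar\zeta\e)+\nu n$. If $M$ is a large multiple of the height, then $SX$ is negligible and the leading parts of $SX^e$ and $SX^n$ vanish. The remaining $M$ have total weight $O(H^\alpha)$.

For the low frequencies, let $k_0=O(\jap h^{-1-\alpha})$ be the kernel of $LP_{\le2\mu}$. Since $U=|U|n$,
\[
(LU)^e=\int k_0(h)\,|U^h|\,\e\cdot n^h\,dh,\qquad(LU)^n=k_0*|U|-\frac12\int k_0(h)\,|U^h|\,|n^h-n|^2\,dh .
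\]
The first integral is a coefficient of order $1$, because $\alpha>1$. The second is one of order $2$, by \eqref{eq:g}. Finally $|U|=(P_{\le\mu}u)^n$, so by \eqref{eq:rule} the term $k_0*|U|$ has charge $0$ and leading part $LP_{\le\mu}\nu_K(\zeta')$.

Altogether, $(L'u)^e$ and $(L'u)^n$ have weighted expansions of charges $1$ and $0$, with leading parts $L'\zeta'$ and $L'\nu_K(\zeta')$. So the components of $X=u\wedge L'u$ have weighted expansions of charges $1$ and $0$ too. The leading part of $X^e$ is $\cT(\zeta')$, where
\[
\cT(w):=i\nu_K(w)L'w-iwL'\nu_K(w).
\]
By \eqref{eq:trunc}, $b_0=|U|^{-1}(P_{\le\mu}X)^e$ up to a negligible term. Hence $b_0$ has a weighted expansion of charge $1$ with leading part $|U|^{-1}P_{\le\mu}\cT(\zeta')$. It follows that $\partial_xA=\Im(b_1\bar b_0)$ has a weighted expansion of charge $0$ without leading part. Since $\partial_xA$ is slow, $P_{>d'/128}A$ and its derivative are negligible. So we need not distinguish $A$ from $P_{\le d'/128}A$.

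Now $\partial_t\zeta=-iA\zeta-b_0\nu+(u\wedge Lu)^e$ and $Z'(w)[iw]=iZ(w)$. Therefore, up to a negligible term,
\[
\partial_tz+iAz=Z'(P_{\le16}\zeta)\Big[P_{\le16}(X^e-b_0\nu)-i[P_{\le16},A]\zeta\Big].
\]
The commutator is an average of products of translates of $\partial_xA$ and $\zeta$. We conclude that $F_\xi$ has a weighted expansion of charge $1$. Its leading part is $\mathcal F(\zeta')$, where
\[
\begin{split}
\mathcal F(w)={}&Z'(P_{\le16}w)\Big[P_{\le16}\big(\cT(w)-|U|^{-1}\nu_K(w)P_{\le\mu}\cT(w)\big)\Big]\\
&-iLZ(P_{\le16}w)-i\cN\big(P_{\xi,d}Z(P_{\le16}w)\big).
\end{split}
\]

\underline{Step 4: cancellation.} Let $w$ be the sum of the atoms with $|\xi_I-\xi|<d/(4K)$. The monomials of order $0$ which contain only these atoms add up to $\mathcal F(w)$. The functions $w$, $Z(w)$ and $\cT(w)$ have spectrum within $d$ of $\xi$. So $P_{\le\mu}\cT(w)=0$, and the projections $P_{\le16}$, $P_{\le H_*}$ and $P_{\xi,d}$ displayed in $\mathcal F(w)$ and $\cT(w)$ act as the identity. By Lemma \ref{la:hamilton}, $\mathcal F(w)$ is negligible. We may therefore assume that
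\begin{equation}\label{eq:far}
\text{each monomial of order $0$ in $F_\xi$ contains an atom with }|\xi_I-\xi|\ge d/(4K).
\end{equation}

\underline{Step 5: two transversal pairs.} In the first term of \eqref{eq:force} we only need those monomials $\mathsf M$ of $F_\xi$ and $\mathsf M'$ of $z$ whose spectra meet $[\xi-2d',\xi+2d']$. Consider $\mathsf M\overline{\mathsf M'}$, with an arbitrary relative translation. It has charge $0$. Let $j$ be its order and $H$ its height.

List the centres $\xi_I$ of its atoms, together with $j$ zeros which stand for the factors $g$. The list has at most $K^3$ entries. Its signed sum has modulus at most $d_1H$, by the choice of $d'$, $d_2$ and $\mu_1$. For the same reason, the signed sum over $\mathsf M'$ alone is within $d_1$ of $\xi$. In particular some entry has modulus at least $H/(16K)$.

We claim that the list contains two disjoint pairs, each at distance at least $d_1H$. Suppose not. If $j\ge1$, Lemma \ref{la:pairs}(2) bounds all entries by $2K^6d_1H<H/(16K)$, a contradiction. If $j=0$, Lemma \ref{la:pairs}(1) bounds the diameter of the list by $2K^3d_1H$. Since $\mathsf M'$ has charge $1$ and at most $K$ atoms, all entries then lie within $3K^4d_1H$ of $\xi$. This forces $H\le64$ and contradicts \eqref{eq:far}. The claim is proved.

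To each of the two pairs we apply Lemma \ref{la:bilinear}(2) or (3). After rescaling, and by \eqref{eq:envelope}, its $\cB$-norm is
\[
\aleq\log(2N)\,N^{\frac12+s}\,\fb_{N,HN}\aleq\log(2N)\,\eps_{HN}^{-\kappa}\,\eps\beta H^{-s}\aleq\eps^{3/4}\beta H^{-s}.
\]
Here we used $\eps_{HN}\ge\eps^{11B}$. All other factors are bounded, so $\|\mathsf M\overline{\mathsf M'}\|_{L^1_{t,x}}\aleq\eps^{3/2}\beta^2H^{-\alpha}$. This compensates the weight $H^\alpha$. Summing over the atoms costs a power of $\log(1/\eps)$, so the first term in \eqref{eq:force} is at most $\eps m/2$.

For the second term we use $\mathsf M\mathsf M'\overline{\mathsf M''}$. Here $\mathsf M$ is a monomial of $\partial_xA$ whose spectrum meets $[-d',d']$, and $\mathsf M',\mathsf M''$ are monomials of $z$ as before. This product has charge $0$ and order at least $1$, and the same argument applies.
\end{proof}

\section{Global existence}\label{s:global}
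We now close the bootstrap and obtain an a priori estimate whose lifespan depends only on the energy.

\begin{theorem}\label{th:apriori}
Let $s\in(\frac12,1)$ and $\sigma\ge1$. There is $C_1$ such that the following holds for all sufficiently small $\eps_0$. Let $u\in L^\infty([0,T_0],H^2_Q)$ solve \eqref{eq:main}, with $T_0\le1$ and $\|u_0\|_{\dot H^s}\le\eps_0/2$. Let $(c_N)$ satisfy \eqref{eq:envelope} and $\|P_Nu_0\|_2\le c_N$ for $N\ge1$. Then
\[
\|P_Nu(t)\|_2\le C_1c_N\qquad\text{for all }N\ge1,\ t\in[0,T_0].
\]
\end{theorem}
\begin{proof}
Replacing $c_N$ by $\max\{c_N,\vartheta\eps_0/N\}$ and letting $\vartheta\to0$ at the end, we may assume that $\inf Nc_N>0$. By the \emph{improved bounds} we mean (H1) and (H2) with $C_1$ in place of $2C_1$ and $\kappa/2$ in place of $\kappa$. They hold for $T=0$.

\underline{(H1) and (H2) imply the improved bounds.} By Proposition \ref{pr:reduction}, Theorem \ref{th:model} applies to each rescaled $z^N$. We use it with $\theta\le\kappa/(4C_*+8)$. For $\frac12\le H_I\le2$ we have
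\[
|P_Iz|^2\preceq\Lambda\sum_\xi|P_{\xi,1/\Lambda}z|^2,
\]
summed over the $\xi\in\Lambda^{-1}\Z$ within $1/\Lambda$ of the support of $P_I$. So $|P_Iz|^2$ has a potential with velocities in $\omega'(I^*)$ and cost $O(\Lambda^{C_*+2}\beta^2)$. Scaling back gives the improved (H2).

By \eqref{eq:pw3} and Theorem \ref{th:model}(2),
\[
\|u_N(t)\|_2\le C\|z^N(0)\|_2+o(1)\,c_N,\qquad\|z^N(0)\|_2\le C\|P_{>\mu N}u_0\|_2\le Cc_N .
\]
Here $C$ does not depend on $C_1$, and $o(1)\to0$ as $\eps_0\to0$, uniformly in $N$. This gives the improved (H1) once $C_1$ is large.

\underline{The improved bounds on $[0,T]$ imply (H1) and (H2) on a longer interval.} We show this on $[0,T+\tau]\cap[0,T_0]$, where $\tau>0$ depends on $u$ and $(c_N)$ but not on $T$. Since $u\in L^\infty_tH^2_Q$,
\[
\|u_N(t)-u_N(T)\|_2\le C(u)\min\{\tau,N^{-2}\}\le C(u)\tau^{1/2}N^{-1}\qquad\text{for }|t-T|\le\tau .
\]
This gives (H1). For (H2), continue a potential $\Phi$ to $t>T$ by $\Phi(x+\omega'(\xi_I)(t-T),T)$, and add
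\[
\chi\Big(\frac{t-T}\tau\Big)\int_{-\infty}^x|P_Iz^N|^2\,dy .
\]
We have $\|\partial_t\e^N\|_\infty\aleq N^\alpha$, and hence $\|z^N\|_2\le C(u)N^{-2}$ and $\|\partial_tz^N\|_2\le C(u)$. So the cost grows by at most $Cc_N^2+C(u)\tau N^{-2}$. This gives (H2) for small $\tau$.

Finitely many applications of these two steps reach $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The symmetry $u\mapsto-u(x,-t)$ lets us restrict to $t\ge0$. The scaling $u(\lambda x,\lambda^\alpha t)$ multiplies $\|u\|_{\dot H^s}$ by $\lambda^{s-1/2}$, so we may assume that $\|u_0\|_{\dot H^s}\le\eps_0/4$.

Let $\sigma\ge s$. For a solution in $L^\infty_tH^2_Q$ we apply Theorem \ref{th:apriori} with $\sigma+1$ in place of $\sigma$ and with
\[
c_N=\max\Big\{\eps_0N^{-\sigma-1},\ \sup_{M\ge1}\|P_Mu_0\|_2\min\big\{(M/N)^{\sigma+1},(M/N)^{1/2}\big\}\Big\}.
\]
For $0\le t\le1$, as long as the solution exists, this gives
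\begin{equation}\label{eq:tails}
N^\sigma\|u_N(t)\|_2\aleq\frac{\eps_0}N+\sum_{M\ge1}\min\Big\{\frac MN,\Big(\frac NM\Big)^{\sigma-\frac12}\Big\}M^\sigma\|P_Mu_0\|_2 .
\end{equation}
The energy and $\|u-Q\|_2$ are conserved, so \eqref{eq:tails} can be iterated over unit time intervals. With $\sigma=2$ and Lemma \ref{la:local}, all data in $H^2_Q$ have global solutions. For general $\sigma$, these solutions obey \eqref{eq:growth}. Moreover, suppose that a family of such data is precompact in $H^\sigma_Q$. Then \eqref{eq:tails} shows that
\begin{equation}\label{eq:equi}
\|u_{>N}(t)\|_{H^\sigma}\to0\quad\text{as }N\to\infty,\text{ uniformly in the family and for bounded }t .
\end{equation}

Now let $u_0\in H^\sigma_Q$. The data $P_{\le M}u_0/|P_{\le M}u_0|$ lie in $H^2_Q$ and converge to $u_0$ in $H^\sigma_Q$. By \eqref{eq:growth} and \eqref{eq:ut}, a subsequence $u^{(k)}$ of their solutions converges to some $u$ locally uniformly, and weakly in $H^\sigma$ at each time. By \eqref{eq:equi}, $\psi\wedge u^{(k)}\to\psi\wedge u$ strongly in $H^s$ for every test function $\psi$. Hence $u$ solves \eqref{eq:main}.

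Both $u^{(k)}$ and $u$ conserve the $L^2$ distance to $Q$. So $u^{(k)}(t)\to u(t)$ strongly in $L^2$, and by \eqref{eq:equi} in $H^\sigma$. Thus $u$ conserves the energy and satisfies \eqref{eq:growth} and \eqref{eq:tails}. Since $u$ is continuous with values in $Q+L^2$, it belongs to $C(\R,H^\sigma_Q)$.

If $\sigma>s+\frac12$, Lemma \ref{la:difference} gives uniqueness, and continuous dependence in $L^2$. Continuous dependence in $H^\sigma$ then follows from \eqref{eq:equi}.
\end{proof}

\appendix

\section{Elementary estimates}

\begin{lemma}\label{la:pairs}
Let $\xi_1,\dots,\xi_l\in\R$, $l\ge2$, and suppose that $|\sum\pm\xi_i|\le\Delta$ for some choice of signs. Suppose that there are no two disjoint pairs of indices for each of which $|\xi_i-\xi_{i'}|\ge\Delta$.
\begin{enumerate}
\item If there are as many plus signs as minus signs, then $\operatorname{diam}\{\xi_i\}\le2l\Delta$.
\item If two of the $\xi_i$ are zero, or if $l$ is even and one of them is zero, then $\max|\xi_i|\le2l^2\Delta$.
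\end{enumerate}
\end{lemma}
\begin{proof}
All but one of the numbers lie within $\Delta$ of some $\xi_*$. For $l\le3$ this is obvious under the hypotheses of (1) or (2). For $l\ge4$, order the numbers and consider the pairs $(1,l-1)$ and $(2,l)$.

The remaining number is then within $l\Delta$ of $q\xi_*$, where $q$ is an integer with $|q|<l$ and $q\equiv l-1\pmod2$. In case (1), $q=1$. In case (2), either a zero is among the $l-1$ numbers or $q$ is odd. Either way $|\xi_*|\le l\Delta$.
\end{proof}

\begin{lemma}\label{la:garding}
Let $\ell\ge1/\delta$. Let $a$ be real with $|\check a(h)|\aleq\delta\jap{\delta h}^{-2}$ and $a\ge\frac12\chi((\cdot-\xi)/\delta)^2$. Then
\[
G_{a,\phi_\ell(\cdot-x)}(w)\ge\frac12\big(\phi_\ell*|P_{\xi,\delta}w|^2\big)(x)-\frac C{\delta\ell}\big(\phi_\ell*|w|^2\big)(x).
\]
\end{lemma}
\begin{proof}
Let $\psi^2=\phi_\ell(\cdot-x)$, $P=P_{\xi,\delta}$ and $a(D)=\frac12P^2+a_0(D)$, so that $a_0\ge0$. Then
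\[
G_{a_0,\psi^2}(w)=\langle a_0(D)\psi w,\psi w\rangle+\frac12\iint(\psi(y)-\psi(y'))^2\,\check a_0(y-y')\,\bar w(y)w(y')\,dy\,dy' .
\]
The first term is nonnegative. Since $|\psi'|\aleq\psi/\ell$, the kernel in the second is
\[
O\big((\delta\ell)^{-1}\phi_\ell(y-y')(\psi(y)^2+\psi(y')^2)\big).
\]
By \eqref{eq:phi} this gives an error of the stated size. Next, $\Re\int\psi^2\bar wP^2w-\int\psi^2|Pw|^2=\Re\langle Pw,[P,\psi^2]w\rangle$. This is of the same size, because $|\psi^2(y+h)-\psi^2(y)|\aleq\frac{|h|}\ell\jap{\delta h}^2\psi^2(y)$.
\end{proof}

\begin{lemma}\label{la:bessel}
For $\delta\le r$ we have $\delta\sum_{\xi\in\delta\Z}|P_{\xi,r}w|^2\aleq r\,\phi_{1/r}*|w|^2$.
\end{lemma}
\begin{proof}
Up to normalization, the numbers $P_{\xi,r}w(x)=\int e^{i\xi h}r\check\chi(rh)w(x-h)\,dh$ are the Fourier coefficients of the $2\pi/\delta$-periodization of $r\check\chi(rh)w(x-h)$. Apply Parseval's identity, and then the Cauchy--Schwarz inequality with $\sum_{q\in\Z}|\check\chi(r(h+2\pi q/\delta))|\aleq1$.
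\end{proof}

\section{Short-time theory}
In this appendix a prime denotes evaluation at $y$, and its absence evaluation at $x$. We write $\mathcal K=c_s|x-y|^{-1-\alpha}$. Symmetrization gives
\begin{equation}\label{eq:det}
\int w\cdot u\wedge Lw=\frac12\iint\mathcal K\,\det(u-u',w,w')\,dx\,dy .
\end{equation}
Three vectors orthogonal to the unit vector $u$ are linearly dependent, so
\begin{equation}\label{eq:det2}
|\det(X,Y,Z)|\le|u\cdot X||Y||Z|+|X||u\cdot Y||Z|+|X||Y||u\cdot Z| .
\end{equation}
Note also that $u\cdot(u-u')=\frac12|u-u'|^2$.

\begin{lemma}\label{la:difference}
Let $\sigma>s+\frac12$, and let $u,\tilde u\in L^\infty([0,T],H^\sigma_Q)$ solve \eqref{eq:main}. Then $\|u(t)-\tilde u(t)\|_2\le e^{Ct}\|u(0)-\tilde u(0)\|_2$, where $C$ depends on the norms of $u$ and $\tilde u$.
\end{lemma}
\begin{proof}
For $w=u-\tilde u$, the expression \eqref{eq:det} equals $\frac12\frac d{dt}\|w\|_2^2$. We have
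\[
u\cdot w=\tfrac12|w|^2,\qquad u\cdot(w'-w)=\tfrac12(|w'|^2-|w|^2)+(u-u')\cdot w' .
\]
Both solutions are H\"older continuous with some exponent $\vartheta\in(s,1)$. So \eqref{eq:det2} gives
\[
|\det(u-u',w,w'-w)|\aleq\min\{1,|x-y|^{2\vartheta}\}(|w|^2+|w'|^2),
\]
and Gr\"onwall's lemma applies.
\end{proof}

\begin{lemma}\label{la:local}
Each $u_0\in H^2_Q$ has a solution in $L^\infty([0,T],H^2_Q)$, where $T>0$ depends only on $\|u_0-Q\|_{H^2}$.
\end{lemma}
\begin{proof}
Restrict $\mathcal K$ to $|x-y|>\iota$, and keep the letter $L$ for the resulting bounded operator. Its symbol lies between $0$ and $|\xi|^\alpha$. The equation is then an ordinary differential equation in $Q+H^2$, and it preserves $|u|=1$ and $\|u-Q\|_2$. Below, $C$ denotes a polynomial in $\|u-Q\|_{H^2}$ which does not depend on $\iota$. From $[L,u]f=fLu-\int\mathcal K(u-u')(f-f')\,dy$ we get
\begin{equation}\label{eq:comm}
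\|[L,u]f\|_2\le C\|f\|_{H^1}.
\end{equation}
Put $v=\partial_xu$ and $f=|v|^2$, and write $\partial_x^2u=w-fu$, so that $w\perp u$. Then
\[
\frac12\frac d{dt}\|\partial_x^2u\|_2^2=\int w\cdot u\wedge Lw-\int w\cdot u\wedge[L,u]f+2\int w\cdot v\wedge Lv-2\int f\,(u\wedge v)\cdot Lv .
\]
In the first term $u\cdot w'=(u-u')\cdot w'$, so \eqref{eq:det} and \eqref{eq:det2} bound it by $\iint\mathcal K|u-u'|^2|w||w'|\le C$. The second term is bounded by \eqref{eq:comm}. So is the third, because $w\wedge v$ is parallel to $u$ and $u\cdot Lv=-[L,u]\cdot v$. The fourth is at most $2\|f\,u\wedge v\|_{H^1}\|v\|_{H^1}\le C$.

Hence the approximate solutions are bounded in $L^\infty_tH^2_Q$ on a common time interval, and their time derivatives are bounded in $L^\infty_tL^2$. As $\iota\to0$, a subsequence converges locally uniformly and weakly to a solution.
\end{proof}

\end{document}
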